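# Prescribing Bott–Chern forms and Chern forms, with rank of optimal order

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pingali and Takhtajan proved that every $\bar\partial\partial$-exact real form of type $\bigoplus(k,k)$ on a complex $n$-manifold is the difference of the Chern character forms of two metrics on some trivial bundle. We prove this for every holomorphic bundle of rank at least $C\,2^n n^{-1/4}$, and show that it fails for every bundle of rank less than $\frac14 2^n n^{-1/4}$. On a compact Kähler manifold one metric suffices: in the same range of ranks, any closed real $(k,k)$-forms representing the Chern classes are simultaneously the Chern forms of a Hermitian metric. The compact complex manifolds on which the one-metric statement holds, in Bott–Chern cohomology, are exactly the pluriclosed ones.

## 1. Introduction

Throughout, $X$ is a connected, second countable complex manifold of dimension $n\ge1$, not necessarily compact. All metrics and forms are smooth. Put
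$$D=\frac{i}{2\pi}\bar\partial\partial,\qquad \Lambda=\bigoplus_{k=0}^n\Lambda^{k,k}_{\mathbb R}T^*X,\qquad \mathcal A=C^\infty(X,\Lambda).$$
For $\eta\in\mathcal A$, write $\eta_k$ for its $(k,k)$-component and $[\eta]$ for its class modulo $\operatorname{Im}\partial+\operatorname{Im}\bar\partial$. The manifold is *pluriclosed* if it has a positive definite $(1,1)$-form $\omega$ with $D\omega=0$.

For a Hermitian metric $h$ on a holomorphic bundle $E$, let $R_h$ be $\frac i{2\pi}$ times the Chern curvature, so that $\operatorname{ch}(E,h)=\operatorname{tr}e^{R_h}$. To a smooth path of metrics associate
$$b(h_\bullet)=\int_0^1\operatorname{tr}\big(h_t^{-1}\dot h_t\,e^{R_{h_t}}\big)\,dt\in\mathcal A. \tag{1}$$
The class $\operatorname{BC}(h_0,h_1)=[b(h_\bullet)]$ depends only on the endpoints [BC, Do, BGS]. It satisfies
$$\operatorname{BC}(h_0,h_1)+\operatorname{BC}(h_1,h_2)=\operatorname{BC}(h_0,h_2),\qquad D\operatorname{BC}(h_0,h_1)=\operatorname{ch}(E,h_1)-\operatorname{ch}(E,h_0).$$

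### Previous results

The strongest general result I know is that of Pingali and Takhtajan [PT, §3.4]. Every form in $D\mathcal A$ equals $\operatorname{ch}(E,h_2)-\operatorname{ch}(E,h_1)$, and every $\eta\in\mathcal A$ of degree at most $2n-2$ represents $\operatorname{BC}(h_1,h_2)$, for two metrics on some trivial bundle $E$. The bundle is built from the form as a direct sum, and no bound on its rank is stated. This is a holomorphic analogue of a lemma of Simons and Sullivan [SS], in which one of the two connections can be taken trivial.

Pingali asked when a given form is a Chern–Weil form of a single metric on a given bundle. The case of $c_1$ is classical. In [P] he notes that the answer was known only in a few special cases, all obtained by conformal changes. He treats an $SU(2)$-invariant example of rank two, and constructs metrics with positive Chern forms on semistable ample bundles over surfaces. Related problems are the prescription of Pontrjagin forms of arbitrary connections [Da] and of Hermitian–Yang–Mills tensors [WYY].

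### New results

The main result is an analogue of Nash's isometric embedding theorem.

**Theorem 1.** *There are an absolute constant $C$ and integers $\rho(n)\le C\,2^n n^{-1/4}$ with the following property. Let $(E,h_0)$ be any Hermitian holomorphic bundle of rank at least $\rho(n)$ on $X$. Let $\eta\in\mathcal A$ have $\eta_0=0$ and $\eta_1$ positive definite. Then there is a metric $h$ on $E$ with*
$$\operatorname{BC}(h_0,h)=[\eta].$$
*It can be chosen arbitrarily close to $h_0$ in the fine $C^0$ topology.*

There is no condition on $\eta_2,\dots,\eta_n$. The positivity of $\eta_1$ cannot be dropped, by (12) below.

**Theorem 2 (two metrics).** *Let $E$ be any holomorphic bundle of rank $r$ on $X$.*

*(a) If $r\ge\rho(n)$, every $\eta\in\mathcal A$ represents $\operatorname{BC}(h_1,h_2)$ for two metrics on $E$. Hence every form in $D\mathcal A$ equals $\operatorname{ch}(E,h_2)-\operatorname{ch}(E,h_1)$.*

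*(b) Conversely, if every form in $D\mathcal A$ is such a difference, then $2r^2\ge\binom{2n-2}{n-1}$. In particular $r\ge\frac14 2^n n^{-1/4}$.*

**Theorem 3 (one metric).** *In (a) and (b), let $(E,h_0)$ have rank at least $\rho(n)$.*

*(a) If $X$ is compact and pluriclosed, every form in $\operatorname{ch}(E,h_0)+D\mathcal A$ equals $\operatorname{ch}(E,h)$ for some metric $h$.*

*(b) If $X$ is Stein, the same holds. In fact every $\eta\in\mathcal A$ represents $\operatorname{BC}(h_0,h)$ for some $h$.*

*(c) If the conclusion of (a) holds for a trivial bundle of some rank on $X$, then $X$ is pluriclosed.*

**Corollary 4.** *Let $X$ be compact Kähler and $\operatorname{rank}E\ge\rho(n)$. For $1\le k\le n$, let $\gamma_k$ be any closed real $(k,k)$-form representing $c_k(E)$. Then there is one metric $h$ with $c_k(E,h)=\gamma_k$ for all $k$.*

For example, an ample bundle on a surface has Chern numbers $0<c_2<c_1^2$ [FL]. Take $\gamma_1$ Kähler and $\gamma_2$ a constant multiple of $\gamma_1^2$. This gives a metric whose forms $c_1$, $c_2$ and $c_1^2-c_2$ are positive. So in rank at least $\rho(2)$ the semistability hypothesis of [P, Theorem 1.1] is unnecessary.

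By Theorem 2(b), the order $2^nn^{-1/4}$ is optimal in all these existence theorems. We do not determine the best constant.

### Method

We perturb $h_0$ by a rapidly oscillating matrix whose nonzero entries are the edges of a graph. To leading order, the edges determine the $(1,1)$-part of (1), the cycles determine the higher parts, and the paths determine the linearization. We construct a graph whose cycles contribute nothing and whose paths make the linearization surjective. A graph on $r$ vertices can have about $r^2$ useful paths, which explains why the rank is of order $(\operatorname{rank}\Lambda)^{1/2}$.

Combining oscillations with an algebraically invertible linearization is Nash's idea [N], developed by Gromov [G]. The iteration in §3 is the Nash–Moser scheme, arranged essentially as in [SR].

## 2. A coloured graph

Consider a finite simple graph with coloured edges and a set $\mathcal P$ of *marked* paths. Paths of length zero are allowed. A walk is *rainbow* if its edges, counted with multiplicity, have distinct colours. We need two properties.

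* **(G1)** No cycle becomes rainbow when one of its edges is deleted.
* **(G2)** Each marked path is rainbow, and is the only rainbow path between its ends.

By (G1), every rainbow walk is a path, and the ends of a rainbow path of length at least two are not adjacent.

For a covector $\theta$ on $\mathbb C^n$ put $\omega(\theta)=\frac i{2\pi}\theta^{1,0}\wedge\theta^{0,1}$. These forms commute and have square zero. A *labelling* assigns a real covector to each colour, and hence a covector $\theta_e$ to each edge. It is *spanning* if the products
$$\omega_P=\prod_{e\in P}\omega(\theta_e),\qquad P\in\mathcal P,$$
span $\bigoplus_k\Lambda^{k,k}_{\mathbb R}$. The non-spanning labellings form a real algebraic set.

**Proposition 5.** *There is such a graph with $O(2^nn^{-1/4})$ vertices which satisfies (G1) and (G2), and whose non-spanning labellings have codimension at least $2n+1$.*

*Proof.* Write $[p]=\{1,\dots,p\}$. A *chain* is a possibly empty sequence of lattice points that is strictly increasing in both coordinates. There are $\binom{p+q}p$ chains in $[p]\times[q]$. They are the vertices of a tree $T(p,q)$, rooted at the empty chain, in which each nonempty chain is joined to the chain obtained by deleting its last point.

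**Construction.** Put
$$s=n-\lceil\tfrac54\log_2n\rceil\ge0,\quad \ell=\lceil n/8\rceil,\quad C_u=\max_{p+q=u}\binom p\ell\binom q\ell,\quad F=\sum_{j\le2\ell}\binom{2n-s+2}{j}.$$
A *unit* is the disjoint union of the following trees.

* For each $(a,b)$ with $a,b\ge0$ and $a+b=s$, one *left tree* $T(a,b)$, said to have type $(a,b)$. To its root we attach $F$ paths of length $\ell$, called *tails*.
* For each $(c,d)\in[n]^2$ with $u=c+d-s\ge2\ell$, exactly $\lceil C_u/n^2\rceil$ *right trees* $T(n-c,n-d)$, said to have type $(c,d)$.

To form $G_M$, take $M$ units and join every left root to every right root by a new path of length $\ell+1$, called a *bridge*. The last edges of all bridges ending at a given right root receive one common colour. Otherwise all colours are distinct.

A marked path starts at any vertex of a left tree and runs to its root. It then either follows an initial segment of a tail, possibly empty, or crosses one bridge and continues to any vertex of the right tree it reaches. We show that $G_{3n}$ has the required properties.

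Every cycle is a union of bridges and passes through at least two right roots. At each of them it repeats a colour. This proves (G1). Marked paths are rainbow. Any other path with the same ends must pass through a right root from one bridge to another, so it is not rainbow. This proves (G2).

**$G_n$ has a spanning labelling.** Spanning means that some minor, polynomial in the labels, is nonzero. It therefore suffices to find complex labels for which the $\omega_P$ span over $\mathbb C$. Let the point $(x,y)\in[n]^2$ stand for the label $dz_x+d\bar z_y$. The products associated with the chains in $[n]^2$ are nonzero multiples of the basis forms $dz_I\wedge d\bar z_J$ with $|I|=|J|$. So it suffices to make every chain occur as the set of labels of a marked path.

Label each edge of a left tree by the point it adds. In a right tree of type $(c,d)$, use the added point translated by $(c,d)$, and label the common colour at its root by $(c,d)$.

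At most $F$ chains of length at most $\ell$ lie in $[n]^2\cap([a,n]\times[b,n])$. Label the tails at each left root of type $(a,b)$ so that all these chains occur as initial segments.

At most $C_{c+d-s}$ chains of length $\ell$ lie in $[n]^2\cap([a,c-1]\times[b,d-1])$. In $G_n$ there are at least that many bridges from type $(a,b)$ to type $(c,d)$. Label their first $\ell$ edges so that all these chains occur.

Now take any chain in $[n]^2$. Choose a monotone lattice path from $(0,0)$ to $(n,n)$ through its points, and let $(a,b)$ be the point of this lattice path with $a+b=s$. The points of the chain with coordinate sum at most $s$ lie in $[a]\times[b]$, so they are supplied by any left tree of type $(a,b)$. The other points lie in $[a,n]\times[b,n]$. If there are at most $\ell$ of them, a tail supplies them. Otherwise let $(c,d)$ be the $(\ell+1)$st. Then $c+d-s\ge2\ell$, a bridge supplies these $\ell+1$ points, and its right tree supplies the rest.

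**Codimension.** Any $j$ units of $G_{3n}$, taken in order and with the bridges among them, form a copy of $G_j$. For $j\le n$, call a labelling of $G_j$ *good* if it extends to a spanning labelling of $G_n$. The empty labelling of $G_0$ is good.

If $j<n$ and a good labelling of $G_j$ is fixed, its extensions to $G_{j+1}$ that are not good lie in a proper algebraic subset. To see this, fix one spanning extension to $G_n$ and vary only the labels of the new colours of $G_{j+1}$.

Given a labelling of $G_{3n}$, inspect the units in order. Accept a unit if, together with the units already accepted, it carries a good labelling. Otherwise reject it. Stop when $n$ units have been accepted; in that case the labelling is spanning. Thus a non-spanning labelling causes at least $2n+1$ rejections.

The first $m$ decisions depend only on the labels of $G_m$. With the labels of $G_{m-1}$ fixed, a rejection at step $m$ confines the new labels of $G_m$ to a proper algebraic subset. Each pattern of decisions defines a semialgebraic set. Counting fibre dimensions, its codimension is at least the number of rejections. There are finitely many patterns, so the codimension claim follows.

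**Size.** The left trees of $G_{3n}$ have $3n2^s\le3\cdot2^nn^{-1/4}$ vertices in total.

Put $f(p)=2^{-p}\binom p\ell$. Then $\sum_pf(p)=2$, and $f(p)\le p^{-1/2}\le\ell^{-1/2}$ for $p\ge\ell$. By log-concavity of $p\mapsto\binom p\ell$,
$$\sum_u2^{-u}C_u=\sum_uf(\lfloor u/2\rfloor)f(\lceil u/2\rceil)\le4\ell^{-1/2}.$$
The trees $T(n-c,n-d)$ with $c+d=s+u$ together have at most $2^{2n-s-u}$ vertices. Since $2^{2n-s}\le2^{n+1}n^{5/4}$, the number of vertices in right trees is at most
$$3n\,2^{2n-s}\sum_{u\ge2\ell}2^{-u}\Big(\frac{C_u}{n^2}+1\Big)\le3n\,2^{2n-s}\Big(\frac4{n^2\sqrt\ell}+2^{1-2\ell}\Big)=O(2^nn^{-1/4}).$$

Finally, $C_u\le\binom u{2\ell}\le F$ for $u\le2n-s$, so the tails and bridges have at most $n^{O(1)}F$ vertices. Here $2n-s+2=n+o(n)$ and $2\ell=n/4+O(1)$. The binary entropy of $1/4$ is less than $0.82$, so $F=O(2^{0.82n})$. ∎

Nash's theorem [N] gives $q_n=O(n^3)$ such that every Riemannian manifold of dimension $2n$, compact or not, has a smooth isometric immersion in $\mathbb R^{q_n}$. Let $G$ be the disjoint union of $G_{3n}$ and $q_n$ isolated edges with distinct new colours. Keep the same marked paths. Let $V$ be the vertex set of $G$, and define
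$$\rho(n)=2|V|+n=O(2^nn^{-1/4}).$$

**Lemma 6.** *Let $\eta_1$ be a positive definite $(1,1)$-form on $X$. For the edges $e$ of $G$ there are smooth real functions $\phi_e$, depending only on the colour of $e$, and smooth functions $a_e>0$, such that the forms $\omega_e=\omega(d\phi_e)$ satisfy*
$$\sum_ea_e^2\,\omega_e=\eta_1,$$
*and the products $\omega_P$, $P\in\mathcal P$, span $\Lambda$ at every point.*

*Proof.* Consider tuples of real functions indexed by the colours of $G_{3n}$. Over each holomorphic chart, the 1-jets with non-spanning differentials form a finite union of submanifolds of codimension greater than $2n$. By Thom's jet transversality theorem, a generic tuple avoids them everywhere.

Choose the amplitudes $a_e>0$ on $G_{3n}$ so small that $\eta'=\eta_1-\sum_{e\in G_{3n}}a_e^2\omega_e$ is positive definite. The linear map $\theta^2\mapsto\omega(\theta)$ on symmetric 2-tensors sends a suitable Riemannian metric to $\eta'$. By Nash's theorem this metric is $\sum_{j=1}^{q_n}d\psi_j^2$. Put the functions $\psi_j$ on the isolated edges, with amplitude $1$. ∎

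## 3. An iteration lemma

Let $\mathbb B\subset\mathbb R^{2n}$ be the closed ball of radius $3$. Suppose we are given a Riemannian metric $g$ on $X$ and a family of smooth charts $\iota:\mathbb B\to X$ such that every point of $X$ is $\iota(0)$ for some $\iota$. Put
$$\|v\|_m=\sup_\iota\|v\circ\iota\|_{C^m}.$$
Here the $C^m$ norm is the largest supremum of a partial derivative of order at most $m$. Matrices carry the operator norm. Call a family $(F_\iota)$ of matrix functions *small* if
$$\sup_\iota\|F_\iota\|_{C^{20}}\le\tfrac1{100}\qquad\text{and}\qquad\sup_\iota\|F_\iota\|_{C^m}<\infty\ \text{ for all }m.$$

Let $A$ assign an $N\times N$ matrix function $A(v)$ to each smooth $v:X\to\mathbb R^N$ with $\|v\|_2\le1$. Assume that
$$A(v)(\iota(z))=A_\iota\big(z,j^2_z(v\circ\iota)\big),$$
where $A_\iota$ is smooth on $\mathbb B\times\mathbb J$ and $\mathbb J$ is the set of 2-jets of norm at most $1$.

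**Lemma 7.** *There is $\delta>0$, depending only on $n$ and $N$, with the following property. Suppose the families $\iota^*g-g_{\rm eucl}$ and $A_\iota-I$ are small. Let $f:X\to\mathbb R^N$ satisfy $\|f\|_{16}\le\delta$ and $\|f\|_m<\infty$ for all $m$. Then there is a family $v_t$, smooth on $X\times[0,1]$, with $v_0=0$, $\|v_t\|_2\le1$ and*
$$\int_0^1A(v_t)\dot v_t\,dt=f.$$

*Proof.* There are linear smoothing operators $\mathcal S_\theta$, $\theta\ge1$, with
$$\|\mathcal S_\theta w\|_{m'}\le C_{m'}\theta^{m'-m}\|w\|_m\quad(m\le m'),\qquad\|w-\mathcal S_\theta w\|_0\le C_m\theta^{-m}\|w\|_m. \tag{2}$$
To construct them, take charts centred at a maximal $\frac12$-separated subset of $X$. The images of the balls of radius $\frac23$ cover $X$. The images of the balls of radius $2$ have bounded multiplicity, by comparison of volumes in one chart. All transition maps are isometries between the metrics $\iota^*g$, so the transformation law for Christoffel symbols bounds their derivatives. We thus obtain a partition of unity $\psi_\nu$, supported in the unit balls, with uniformly bounded derivatives. Let $\psi'_\nu$ be a standard cutoff equal to $1$ on the unit ball and supported in the ball of radius $2$. Set
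$$\mathcal S_\theta w=\sum_\nu\psi'_\nu\cdot\big(\kappa_\theta*(\psi_\nu w)\big),$$
where $\kappa_\theta(z)=\theta^{2n}\kappa(\theta z)$ and $\kappa$ is a real Schwartz function with $\hat\kappa=1$ near $0$. The Euclidean convolution estimates give (2).

For $\|u\|_2,\|u'\|_2\le1$, the standard product and composition inequalities on $\mathbb B$ give
$$\|A(u)^{\pm1}w\|_m\le C_m\big(\|w\|_m+\|u\|_{m+2}\|w\|_0\big),\qquad\|A(u)-A(u')\|_0\le C\|u-u'\|_2. \tag{3}$$
The constants in (2) and (3) depend only on $n$ and $N$ when no norm of order above $18$ is involved.

Let $\theta_{j+1}=\theta_j^{3/2}$, with $\theta_0$ large, and put $\delta=\theta_0^{-6}$. Starting from $u_0=0$ and $f_0=f$, define
$$w_j=\mathcal S_{\theta_j}\big(A(u_j)^{-1}f_j\big),\qquad u_{j+1}=u_j+w_j,\qquad f_{j+1}=f_j-\int_0^1A(u_j+tw_j)w_j\,dt.$$
Then
$$f_{j+1}=A(u_j)(1-\mathcal S_{\theta_j})A(u_j)^{-1}f_j+\int_0^1\big(A(u_j)-A(u_j+tw_j)\big)w_j\,dt.$$
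Put $M_{j,m}=1+\|u_j\|_{m+2}+\|f_j\|_m$. As long as $\|f_j\|_0$, $\|u_j\|_2$ and $\|u_{j+1}\|_2$ are at most $1$, (2) and (3) give
$$\|w_j\|_m\le C_m\theta_j^m\|f_j\|_0,\qquad M_{j+1,m}\le C_m\theta_j^2M_{j,m}, \tag{4}$$
$$\|f_{j+1}\|_0\le C_m\theta_j^{-m}M_{j,m}+C\theta_j^2\|f_j\|_0^2. \tag{5}$$
The first inequality in (4) does not need the bound on $u_{j+1}$.

We claim that $\|f_j\|_0\le\theta_j^{-6}$ and $M_{j,16}\le\theta_j^6$ for all $j$, provided $\theta_0$ is large in terms of $n$ and $N$. This holds for $j=0$. If it holds up to $j$, then $\|u_{j+1}\|_2\le C\sum_l\theta_l^{-4}\le1$. So (4) and (5) apply and give
$$M_{j+1,16}\le C\theta_j^8\le\theta_{j+1}^6,\qquad\|f_{j+1}\|_0\le C\theta_j^{-10}\le\theta_{j+1}^{-6}.$$
This proves the claim.

For each $m$, (4) shows that $M_{j,m}\theta_j^{-6}$ is eventually decreasing, hence bounded. Suppose $\|f_j\|_0=O(\theta_j^{-p})$ with $p\ge6$. Then (5), with $m$ large, gives $\|f_{j+1}\|_0=O(\theta_{j+1}^{-(4p-4)/3})$, and $(4p-4)/3\ge p+\frac23$. Hence $\|f_j\|_0$ decays faster than every power of $\theta_j$. By (4), so does each $\|w_j\|_m$.

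Let $v_t$ traverse the segment from $u_j$ to $u_{j+1}$ during $[1-2^{-j},1-2^{-j-1}]$, using one fixed smooth time profile that is constant near its ends. Put $v_1=\lim u_j$. Since $2^{jl}\|w_j\|_m\to0$ for all $l$ and $m$, the family is smooth up to $t=1$. The integral equals $\sum_j(f_j-f_{j+1})=f$. ∎

## 4. Proof of Theorem 1

Take $\phi_e$, $a_e$ and $\omega_e$ from Lemma 6. The bundle map
$$W:X\times\mathbb R^{\mathcal P}\to\Lambda,\qquad Ww=\sum_Pw_P\,\omega_P,$$
is onto. Fix a smooth right inverse $W^+$.

A smooth complex bundle of rank greater than $n$ on $X$ has a nowhere zero section. Since $\operatorname{rank}E\ge2|V|+n$, we can therefore choose smooth $h_0$-orthonormal sections of $E$ indexed by $V\times\mathbb Z/2$. For $p,q\in V$ and $\nu\in\mathbb Z$, let $\mathbf e^\nu_{pq}$ be the matrix unit in the copy $\nu\bmod2$, extended by zero on the orthogonal complement. The two copies let the frequency vary over a noncompact manifold.

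### 4.1. The scale

Choose a locally finite family of closed holomorphic coordinate balls $\overline U_\alpha$, $\alpha=1,2,\dots$, and compact sets $K_\alpha\subset U_\alpha$ that cover $X$. On each $\overline U_\alpha$, complete the chosen sections to a smooth unitary frame of $E$. Fix a Riemannian metric $g_0$ on $X$.

Our small parameter is a smooth function $\varepsilon:X\to(0,1)$. We may require $\varepsilon|_{\overline U_\alpha}$ to lie in a prescribed neighbourhood of $0$ in $C^\infty(\overline U_\alpha)$, simultaneously for all $\alpha$. Indeed, take a locally finite, compactly supported partition of unity and add its members with sufficiently small positive coefficients.

For $x\in K_\alpha$, define in the coordinates of $U_\alpha$
$$\iota_{\alpha,x}(z)=x+\varepsilon(x)\,g_0(x)^{-1/2}z,\qquad z\in\mathbb B.$$
Given a tensor depending on $\varepsilon$, take its coefficients in the fixed coordinates and frame of $U_\alpha$ and compose them with $\iota_{\alpha,x}$. Call the tensor $O(1)$ if, for each $\alpha$ and $m$, the $C^m(\mathbb B)$ norms of these functions stay bounded as $\varepsilon\to0$ in $C^\infty(\overline U_\alpha)$, uniformly for $x\in K_\alpha$. Call it $o(1)$ if these norms tend to zero. We use the same notation for functions given directly on $\mathbb B$. No uniformity in $\alpha$ is implied.

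The chain rule gives the following facts.

* A tensor independent of $\varepsilon$ equals its value at $x$ plus $o(1)$.
* Both $\varepsilon$ and $d\varepsilon$ are $o(1)$, and $\varepsilon/\varepsilon(x)=1+o(1)$.
* A coordinate derivative multiplied by $\varepsilon$ preserves the classes $O(1)$ and $o(1)$.

Let $S=O(1)$ be a self-adjoint endomorphism of $(E,h_0)$. Put $H=1+\varepsilon S$ and $h=h_0H$. Then
$$R_h=R_{h_0}+\frac i{2\pi}\bar\partial(H^{-1}\partial_0H),$$
where $\partial_0$ is the $(1,0)$-part of the Chern connection of $h_0$. The connection coefficients in our frames do not depend on $\varepsilon$. Hence $H^{-1}\partial_0H=\varepsilon\,\partial S+o(1)$, and
$$\varepsilon R_h=\varepsilon^2DS+o(1), \tag{6}$$
where $\partial$ and $D$ act entrywise in the frame.

Let $\mathcal N$ be the automorphism of $\Lambda$ that multiplies $(k,k)$-forms by $\varepsilon^{k-1}$. For a path of metrics of the above form we have exactly
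$$\mathcal N\operatorname{tr}\big(h^{-1}\dot h\,e^{R_h}\big)=\operatorname{tr}\big(H^{-1}\dot S\,e^{\varepsilon R_h}\big). \tag{7}$$

### 4.2. An approximate solution

Choose $\chi\in C_c^\infty(-1,1)$ with $\chi\ge0$ and $\sum_{\nu\in\mathbb Z}\chi(t-\nu)^2=1$. Put
$$\tau=-\log_2\varepsilon,\qquad\chi_\nu=\chi(\tau-\nu),\qquad\lambda_\nu=2^\nu\varepsilon=2^{\nu-\tau}.$$
At each point, $\chi_\nu\ne0$ for at most one even and one odd $\nu$.

Orient the edges of $G$. For an edge $e$ from $p$ to $q$, put $\phi_{pq}=-\phi_{qp}=\phi_e$, $a_{pq}=a_{qp}=a_e$ and $\omega_{pq}=\omega_{qp}=\omega_e$. Summing over $\nu$ and over ordered adjacent pairs $(p,q)$, define
$$S_0=\sum\chi_\nu\lambda_\nu^{-1}a_{pq}\,e^{i2^\nu\phi_{pq}}\,\mathbf e^\nu_{pq},\qquad\Omega=\sum\chi_\nu\lambda_\nu a_{pq}\,e^{i2^\nu\phi_{pq}}\,\omega_{pq}\,\mathbf e^\nu_{pq}.$$
The endomorphism $S_0$ is smooth and self-adjoint.

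In the chart $\iota_{\alpha,x}$ we have $\tau=\tau(x)+o(1)$, so only indices with $|\nu-\tau(x)|\le2$ occur. For these, $\chi_\nu$, $\lambda_\nu^{\pm1}$ and $a_{pq}$ are bounded constants plus $o(1)$. For any fixed real function $\phi$, we have $e^{i2^\nu\phi}=O(1)$ and
$$\varepsilon^2De^{i2^\nu\phi}=e^{i2^\nu\phi}\big(\lambda_\nu^2\,\omega(d\phi)+i\varepsilon\lambda_\nu D\phi\big).$$
Therefore
$$S_0=O(1),\qquad\Omega=O(1),\qquad\varepsilon^2DS_0=\Omega+o(1). \tag{8}$$

In either block, the $(p,q)$ entry of $\Omega^k$ is a sum over walks of length $k$ from $p$ to $q$. Only rainbow walks contribute, because $\omega_e$ depends only on the colour of $e$ and $\omega_e^2=0$. By (G1), this entry vanishes when $k\ge2$ and $p,q$ are adjacent. Also $\operatorname{tr}S_0=0$. Hence
$$\operatorname{tr}(S_0\Omega)=2\sum_\nu\chi_\nu^2\sum_ea_e^2\omega_e=2\eta_1,\qquad\operatorname{tr}(S_0\Omega^k)=0\quad(k\ne1).$$

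Let $\beta$ be the form (1) for the path $h_0(1+t\varepsilon S_0)$. By (6), (7) and (8),
$$\mathcal N\beta=\int_0^1\operatorname{tr}(S_0e^{t\Omega})\,dt+o(1)=\eta_1+o(1).$$
Since $\eta_0=0$, we also have $\mathcal N\eta=\eta_1+\varepsilon\eta_2+\dots=\eta_1+o(1)$. Thus
$$\mathcal N(\eta-\beta)=o(1). \tag{9}$$

### 4.3. The linearization

For a marked path $P=(p_0,\dots,p_k)$ put
$$a_P=\prod_ja_{p_{j-1}p_j},\qquad\phi_P=\sum_j\phi_{p_{j-1}p_j},\qquad\sigma_k=\sum_\nu\chi_\nu^{k+1}\lambda_\nu^k.$$
Here $\sigma_k$ is a smooth, strictly positive, periodic function of $\tau$. Where $\chi_\nu\neq0$, property (G2) shows that the $(p_0,p_k)$ entry of $e^\Omega$ in block $\nu\bmod2$ is
$$\frac1{k!}(\chi_\nu\lambda_\nu)^ka_P\,e^{i2^\nu\phi_P}\,\omega_P.$$
The $(p_k,p_0)$ entry is its conjugate. So the self-adjoint endomorphism
$$B_P=\frac{k!}{2a_P\sigma_k}\sum_\nu\chi_\nu\big(e^{i2^\nu\phi_P}\mathbf e^\nu_{p_0p_k}+e^{-i2^\nu\phi_P}\mathbf e^\nu_{p_kp_0}\big)$$
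is $O(1)$ and satisfies $\operatorname{tr}(B_Pe^\Omega)=\omega_P$. This includes the case $k=0$. With $B(w)=\sum_Pw_PB_P$, we obtain
$$\operatorname{tr}\big(B(w)e^\Omega\big)=Ww. \tag{10}$$

Let $\mu:X\to(0,1]$ be a smooth function, to be chosen before $\varepsilon$. Use the norms of §3 for the charts $\iota_{\alpha,x}$. For $v:X\to\mathbb R^{\mathcal P}$ with $\|v\|_2\le1$, put
$$H(v)=1+\varepsilon\big(S_0+\mu B(v)\big),\qquad h(v)=h_0H(v),$$
$$L(v)w=\operatorname{tr}\big(H(v)^{-1}B(w)\,e^{\varepsilon R_{h(v)}}\big).$$
By (7), $L(v)$ maps $\mathbb R^{\mathcal P}$ to $\Lambda$, and every path $v_t$ satisfies
$$\mathcal N\,b\big(h(v_\bullet)\big)=\mu\int_0^1L(v_t)\dot v_t\,dt. \tag{11}$$

In the chart $\iota=\iota_{\alpha,x}$, the map $L(v)$ is a smooth function of $z$ and of the 2-jet of $v\circ\iota$. We now use $O(1)$ and $o(1)$ for functions on $\mathbb B\times\mathbb J$. The computation of (6) remains valid in this sense, since the jet variables enter only polynomially and through $H(v)^{-1}=1+o(1)$. For fixed $\mu$ it gives
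$$\varepsilon R_{h(v)}=\Omega+\mu(x)Y+o(1),\qquad Y=\varepsilon^2D\big(B(v)\big).$$
Here $Y$ is linear in the 2-jet, with $O(1)$ coefficients that do not involve $\mu$. The exponential of a matrix of 2-forms is a polynomial. So (10) gives
$$L=W+\mu(x)Q+o(1),$$
where $Q=O(1)$ with bounds independent of $\mu$.

Define
$$A(v)=I+W^+\big(L(v)-W\big),\qquad f=\mu^{-1}W^+\mathcal N(\eta-\beta),\qquad g=\varepsilon^{-2}g_0.$$
Then $WA(v)=L(v)$. For fixed $\mu$, using (9), we have
$$A_\iota-I=\mu(x)W^+Q+o(1),\qquad f=o(1),\qquad\iota^*g-g_{\rm eucl}=o(1).$$

### 4.4. The exact solution

First choose $\mu$. Take it so small on each $K_\alpha$ that $\mu(x)\|W^+Q\|_{C^{20+\alpha}}\le\frac1{200}$ for all $x\in K_\alpha$, whenever $\varepsilon$ is close enough to $0$ in $C^\infty(\overline U_\alpha)$. This is possible by local finiteness.

Then choose $\varepsilon$ so that, for all $\alpha$ and all $x\in K_\alpha$, the chart $\iota=\iota_{\alpha,x}$ maps into $U_\alpha$ and
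$$\|A_\iota-I\|_{C^{20+\alpha}}\le\tfrac1{100},\qquad\|\iota^*g-g_{\rm eucl}\|_{C^{20+\alpha}}\le\tfrac1{100},\qquad\|f\circ\iota\|_{C^{20+\alpha}}\le\delta.$$
Here $\delta$ comes from Lemma 7 with $N=|\mathcal P|$. Require also that, for $|v|\le1$, the norm $|H(v)-1|$ is less than $\frac12$ and less than any prescribed positive continuous function on $X$. Then all metrics used are positive definite and as close to $h_0$ as desired.

For each $m$, these conditions bound the $C^m$ norms for all but finitely many $\alpha$. For the remaining $\alpha$, the norms are bounded because $K_\alpha$ is compact. So Lemma 7 applies and gives a smooth path with $v_0=0$ and $\int_0^1A(v_t)\dot v_t\,dt=f$.

Apply $\mu W$ to this equation. By (11), we get $b(h(v_\bullet))=\eta-\beta$. Hence
$$\operatorname{BC}\big(h_0,h(v_1)\big)=\operatorname{BC}\big(h_0,h(0)\big)+\operatorname{BC}\big(h(0),h(v_1)\big)=[\beta]+[\eta-\beta]=[\eta].$$
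This proves Theorem 1. ∎

## 5. Proofs of the other results

Let $r=\operatorname{rank}E\ge\rho(n)$, let $h_0$ be a metric on $E$, and let $\eta\in\mathcal A$ be arbitrary. Put $h'=e^{\eta_0/r}h_0$. Then $\operatorname{BC}(h_0,h')=[\xi]$ for some $\xi\in\mathcal A$ with $\xi_0=\eta_0$. Applying Theorem 1 to $h'$ and $\eta-\xi+\omega$ gives the following statement.

$(*)$ *For every real $(1,1)$-form $\omega>\xi_1-\eta_1$, there is a metric $h$ with $\operatorname{BC}(h_0,h)=[\eta+\omega]$.*

**Proof of Theorem 2(a).** Using a partition of unity, choose $\omega>0$ with $\omega>\xi_1-\eta_1$. Theorem 1 gives $h_1$ with $\operatorname{BC}(h_0,h_1)=[\omega]$. Statement $(*)$ gives $h_2$ with $\operatorname{BC}(h_0,h_2)=[\eta+\omega]$. Hence $\operatorname{BC}(h_1,h_2)=[\eta]$. ∎

**Proof of Theorem 2(b).** Fix holomorphic coordinates centred at a point, and a holomorphic frame of $E$ there. Let $\zeta_1,\dots,\zeta_M$ be a basis of the constant real forms of types $(k,k)$ in $z_1,\dots,z_{n-1}$. Thus
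$$M=\sum_k\binom{n-1}k^2=\binom{2n-2}{n-1}.$$
Given real polynomials $p_j$ in the $2n$ real coordinates, choose real functions $f_j$, compactly supported in the chart, with $\partial^2f_j/\partial z_n\partial\bar z_n=p_j$ near $0$. Near $0$, the coefficient of $\frac i{2\pi}d\bar z_n\wedge dz_n\wedge\zeta_j$ in $D(\sum_l f_l\zeta_l)$ is $p_j$. So these $M$ coefficients of forms in $D\mathcal A$ have arbitrary $m$-jets at $0$.

The $m$-jet of $\operatorname{ch}(E,h_2)-\operatorname{ch}(E,h_1)$ is a smooth function of the $(m+2)$-jets of two positive Hermitian $r\times r$ matrix functions. By the hypothesis and Sard's theorem,
$$2r^2\binom{m+2+2n}{2n}\ge M\binom{m+2n}{2n}.$$
Letting $m\to\infty$ gives $2r^2\ge M$. Finally, $M\ge4^{n-1}/(2\sqrt n)$. ∎

**Proof of Theorem 3.** For (a), apply $(*)$ with $\omega$ a large multiple of a pluriclosed metric. Since $D\omega=0$, we get $\operatorname{ch}(E,h)=\operatorname{ch}(E,h_0)+D\eta$.

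For (b), let $\psi$ be a smooth strictly plurisubharmonic exhaustion. If $c$ is convex and increases fast enough, then $\omega=i\partial\bar\partial(c\circ\psi)$ satisfies $\omega>\xi_1-\eta_1$. Since $[\omega]=0$, statement $(*)$ gives the result.

For (c), we use the computation behind the convexity of Donaldson's functional [Do]. Let $h_0$ be the standard metric on a trivial bundle. Write any other metric as $h=e^S$ with $S$ Hermitian. Along the path $h_t=e^{tS}$,
$$h_t^{-1}\dot h_t=S,\qquad R_{h_t}=\frac i{2\pi}\bar\partial\int_0^te^{-uS}(\partial S)e^{uS}\,du.$$
For a matrix $\gamma$ of $(1,0)$-forms, $\operatorname{tr}(S\,\bar\partial\gamma)=\bar\partial\operatorname{tr}(S\gamma)+\operatorname{tr}(\gamma\wedge\bar\partial S)$. So the $(1,1)$-component of $\operatorname{BC}(h_0,h)$ is represented by the semipositive form
$$\kappa=\frac i{2\pi}\int_0^1(1-u)\operatorname{tr}(Z_u\wedge Z_u^*)\,du\ \ge0,\qquad Z_u=e^{-uS/2}(\partial S)e^{uS/2}. \tag{12}$$
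In particular $\operatorname{ch}_2(E,h)=D\kappa$.

Now take any positive definite $(1,1)$-form $\omega$. By hypothesis, some $h$ has $\operatorname{ch}_2(E,h)=-D\omega$. Then $\omega+\kappa$ is positive definite and $D(\omega+\kappa)=0$, so $X$ is pluriclosed. ∎

**Proof of Corollary 4.** Fix a metric $h_0$. By the $\partial\bar\partial$-lemma, $\gamma_k-c_k(E,h_0)\in D\mathcal A$. Newton's identities give $\operatorname{ch}_k=N_k(c_1,\dots,c_k)$, where $N_k$ is a nonzero multiple of $c_k$ plus a polynomial in $c_1,\dots,c_{k-1}$. For closed $\gamma\in\mathcal A$ we have $D\xi\wedge\gamma=D(\xi\wedge\gamma)$. Hence
$$N_k(\gamma_1,\dots,\gamma_k)-\operatorname{ch}_k(E,h_0)\in D\mathcal A.$$
Theorem 3(a) gives a metric $h$ with $\operatorname{ch}_k(E,h)=N_k(\gamma_1,\dots,\gamma_k)$ for $1\le k\le n$. Induction on $k$ gives $c_k(E,h)=\gamma_k$. ∎
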